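# Capturing Polynomial Time on Unit Disk Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that unit disk graphs can be canonized in polynomial time. The algorithm is given only the abstract graph and never constructs a placement of the disks. It follows that the isomorphism problem for unit disk graphs, whose complexity has been open, is solvable in polynomial time. It also follows that there is a logic, in the sense of Gurevich, that captures polynomial time on this graph class. The dimension is best possible: for unit ball graphs in three-dimensional space, isomorphism is as hard as for arbitrary graphs.

**Keywords:** unit disk graphs, descriptive complexity, canonization, isomorphism problem, polynomial time

## 1. Introduction

Descriptive complexity measures the difficulty of a property by the logic needed to define it. Fagin's theorem [Fag74] matches NP with existential second-order logic. Immerman [Imm86] and Vardi [Var82] matched PTIME with fixed-point logic FP, provided that the input carries a linear order. Gurevich [Gur88] asked whether any logic captures PTIME without such an order, and this is still unknown. On a restricted class of graphs, one can try to supply the missing order by canonization, that is, by computing an ordered copy that depends only on the isomorphism type.

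For classes that are closed under minors, this approach has been completed: fixed-point logic with counting, FP+C, captures PTIME whenever a minor is excluded [Gro17]. Classes that are only closed under induced subgraphs are much less well understood. On chordal graphs and on line graphs, the problem is as hard as in general [Gro10]. Positive results are known, for example, for interval graphs [Lau10] and permutation graphs [Gru17]. At the end of [Gro10], Grohe proposed further classes, among them chordal claw-free graphs, graphs of bounded clique width, and classes of disk intersection graphs. Grußien [Gru19] settled the first case, and Grohe and Neuen [GN23] the second.

In this paper we turn to the third case. A *unit disk graph* is the intersection graph of a family of congruent disks in the plane. These graphs contain arbitrarily large cliques and have unbounded clique width, so neither of the general theorems above applies. It is NP-hard to recognize them [BK98], and a placement of the disks may need exponentially many bits [MM13]. Even the complexity of their isomorphism problem has been open (see [Ueh14, Neu16]). Neuen [Neu16] found a polynomial-time isomorphism test for intersection graphs of axis-parallel unit squares. For unit disks, to our knowledge, nothing better was known than the quasipolynomial bounds for arbitrary graphs [Bab16, HJ26].

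Our main result is a polynomial-time canonization algorithm for unit disk graphs. It yields a polynomial-time isomorphism test and a logic that captures PTIME on this class. The logic is FP evaluated on the canon; we do not claim that FP+C suffices. We also show that the result does not extend to dimension three, unless graph isomorphism is in PTIME.

The proof rests on a study of large cliques. If a unit disk graph has no large cliques, then it has bounded degree and Luks's method [Luk82, BL83] applies. Large cliques, however, can be joined by matchings, and such matchings can be chained over long distances. If a chain could rearrange its strands freely, then arbitrary graphs could be encoded. We prove that every such matching carries a hidden cyclic order, and that any two of these orders agree where they meet. As a result, a partition of the vertex set can either be refined under the control of a group with restricted composition factors, or the graph falls apart into pieces that can be treated separately.

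Several of our tools are adapted from earlier work. Neuen [Neu16] also combines color refinement with Luks's method. Complementing edges between cells in order to disconnect a graph is used in [GN23]. The use of eigenspaces of bounded dimension goes back to [BGM82]. The geometry of non-adjacent pairs was studied in [CCJ90, AZ18, BBB+21], where Lemma 3.1 and the accompanying parity argument appear. Lemma 5.2 is a version of results of Miller [Mil83] and of Schweitzer and Wiebking [SW19]; we prove it in the form that we need.

### Structure

Section 2 fixes notation and recalls the group-theoretic tools. In Section 3 we introduce links between the cells of a partition, equip them with cyclic orders, and prove that these orders are compatible. Section 4 uses this to refine a partition or to decompose the graph. The canonization algorithm follows in Section 5. We draw consequences in Section 6 and close with open questions in Section 7.

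## 2. Basic Definitions and Notation

We write $[n]$ for $\{1,\dots,n\}$.

### 2.1. Graphs and Partitions

Graphs are finite, simple and undirected. Two vertices are *near* if they are equal or adjacent, and *far* otherwise. A *realization* of a graph maps its vertices to points of the plane such that $x$ and $y$ are near exactly if their distance $|xy|$ is at most $1$. A *unit disk graph* is a graph that has a realization. In proofs we fix a realization and identify vertices with their points. The algorithms never use it.

Let $\mathcal P$ be a partition of the vertex set. Its members are called *cells*. For cells $C,C'$, we regard a relation $R\subseteq C\times C'$ as a bipartite graph, using two copies of $C$ if $C=C'$. Its *density* is $|R|/(|C||C'|)$. It is *biregular* if the degree is constant on each side. The *density of the pair* $(C,C')$ is the density of the nearness relation. The partition is *equitable* if nearness is biregular for all pairs of cells.

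The *flip graph* of $(G,\mathcal P)$ arises from $G$ by complementing the edges between $C$ and $C'$ for every pair of cells, equal or not, of density greater than $1/2$.

### 2.2. Frames

A finite group belongs to the class $\Gamma_d$ if each of its non-abelian composition factors embeds into the symmetric group $S_d$. This class is closed under subgroups, quotients and extensions, and it contains all solvable groups. The constant $d$ will be fixed in Section 4. By [BCP82], there is a constant $c=c(d)$ such that every primitive permutation group of degree $q$ in $\Gamma_d$ has order at most $q^c$. We use the standard polynomial-time algorithms for permutation groups [Ser03].

A *labeling* of a finite set $\Omega$ is a bijection $\lambda\colon\Omega\to[|\Omega|]$. A *frame* on $\Omega$ is a coset $\Lambda=\{\gamma\circ\lambda\mid\gamma\in\Gamma\}$, where $\lambda$ is a labeling and $\Gamma\le S_{|\Omega|}$ belongs to $\Gamma_d$. We call $\Gamma$ the *group of* $\Lambda$. Groups are represented by canonical generating sets, so they can be compared and sorted like strings. A *subframe* is a frame contained in another one.

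A construction is *invariant* if it commutes with renaming the elements of its input. Labels are numbers and are not renamed.

**Theorem 2.1** (Babai and Luks [BL83]). *Fix $k$. Given a frame $\Lambda$ on $\Omega$ and a map $w$ from $\Omega^k$ to strings, one can compute, invariantly and in polynomial time, a map $w^*$ on $k$-tuples of labels and the non-empty subframe of all $\lambda\in\Lambda$ that transform $w$ into $w^*$.*

We say that this subframe is obtained by *restricting* $\Lambda$ *by* $w$. Two further operations are invariant and take polynomial time.

*Induced frames.* A frame on $\Omega$ induces a frame on $\Omega^k$ by lexicographic numbering. It also induces a frame on any family of disjoint non-empty subsets of $\Omega$: restrict by the relation of lying in a common member, and number the members by their least labels. In particular, it induces a frame on every subset of $\Omega$.

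*Assembly.* Suppose we have a frame on a set $I$ and, for each $i\in I$, a frame $\Lambda_i$ on a set $\Omega_i$. Restrict the frame on $I$ by the map that sends $i$ to $|\Omega_i|$ and the group of $\Lambda_i$. Then concatenate arbitrary members of the $\Lambda_i$ in any order that the restricted frame allows. The resulting labelings form a frame on the disjoint union of the $\Omega_i$, because $\Gamma_d$ is closed under extensions.

### 2.3. Canonization and Capturing

A *canonization algorithm* for a class $\mathcal C$ maps each $G\in\mathcal C$ to an isomorphic graph on $[|V(G)|]$, its *canon*, such that isomorphic graphs get equal canons.

Following Gurevich [Gur88], a *logic* consists of a decidable set of sentences and an isomorphism-invariant satisfaction relation. It *captures* PTIME on $\mathcal C$ if two conditions hold. First, each sentence can be translated effectively into a polynomial-time algorithm that evaluates it. Second, each isomorphism-invariant property that is decidable in polynomial time agrees on $\mathcal C$ with some sentence.

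## 3. Links and their Structure

Throughout this section, $G$ is a unit disk graph with a fixed realization.

### 3.1. Edges Between Two Cliques

**Lemma 3.1.** *Let $a,b$ and $x,y$ be far pairs such that the other four pairs are near. Then $x$ and $y$ lie strictly on opposite sides of the line $ab$.*

*Proof.* Assume that they lie in the same closed half-plane. If $x$ lies in the triangle $aby$, then $|xy|\le\max(|ay|,|by|)\le1$. The same holds with $x$ and $y$ exchanged. Otherwise, $ab$ and $xy$ are opposite sides of a convex quadrilateral. Then $|ab|+|xy|$ is at most the sum of the diagonals, which is at most $2$. Each case contradicts the assumption that both pairs are far. ∎

We call $(x,y,v,u)$ a *square* if these vertices induce a 4-cycle in this order. By Lemma 3.1, the diagonals $xv$ and $yu$ cross, so a square is a convex quadrilateral. In particular, $u$ and $v$ lie on the same side of the line $xy$.

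**Lemma 3.2.** *Let $C,C'$ be disjoint cliques such that the bipartite graph of far pairs between them is connected. Then there are linear orders on $C$ and $C'$ such that, for every square $(x,y,v,u)$ with $x,y\in C$ and $u,v\in C'$, the following are equivalent:*

1. *$x<y$;*
2. *$u<v$;*
3. *$u$ and $v$ lie to the left of the line directed from $x$ to $y$.*

*Proof.* Call $u-a$ a *far vector* if $a\in C$ and $u\in C'$ are far. Let $u-a$ and $v-a$ be far vectors, and let $e$ be a unit vector in the cone that they generate. We claim that no far vector $w-b$ has direction $-e$.

Since $|uw|\le1<|ua|$, we have $\langle u-a,w-a\rangle>0$, and likewise for $v$. Hence $\langle e,w-a\rangle>0$. But $w-b=-te$ with $t>1$ would give $\langle e,w-a\rangle=-t+\langle e,b-a\rangle<0$. This proves the claim. By symmetry, it also holds for two far vectors that share their end in $C'$.

By connectivity, the directions in all these cones form a closed arc whose ends are directions of far vectors, or the whole circle. By the claim, it is an arc of less than $180^\circ$. Thus, some vector $e_0$ has a positive inner product with every far vector. Turn the plane so that $e_0$ points upwards, and order $C$ and $C'$ from left to right, breaking ties arbitrarily.

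Now consider a square $(x,y,v,u)$. The far vectors $v-x$ and $u-y$ point to the same side of the line $xy$. Their inner products with $y-x$ are positive and negative, respectively. Hence, the normal of $xy$ on that side is a positive combination of them, and it has a positive inner product with $e_0$. So the line $xy$ is not vertical, and $u,v$ lie above it. In the same way, $x,y$ lie below the line $uv$. As the square is convex, the equivalences follow. ∎

### 3.2. Tame Partitions and Links

We fix a constant $\delta$ with $0<\delta\le1/160$ that is small enough for Lemma 3.3. A partition $\mathcal P$ is *tame* if

- it is equitable,
- every pair of cells has density less than $\delta$ or greater than $1-\delta$, and
- every pair $(C,C)$ has density greater than $1-\delta$.

Any two vertices in a cell of a tame partition are near a common vertex. So all cells have Euclidean diameter at most $2$.

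Let $\mathcal P$ be tame. The *sparse relation* of a pair $(C,C')$ is nearness if the density is less than $\delta$, and farness otherwise. The sparse relations are exactly the edges of the flip graph. If the sparse relation of $(C,C')$ is non-empty, we call $(C,C')$ a *link at* $C$. It is a *near link* or a *far link* according to its sparse relation. A link $(C,C)$ is always a far link.

The *blocks* of a link are the connected components of its sparse relation, viewed as a bipartite graph. They partition both $C$ and $C'$. A link is *wide* if it has at least $12$ blocks and both of these partitions have classes of equal size.

**Lemma 3.3.** *If $\delta$ is small enough, then both cells of every near link are cliques.*

*Proof.* Let $(C,C')$ be a near link, and assume that $C$ is not a clique. Choose a random tuple $(x,x',u,u')$ as follows. The vertex $x\in C$ is uniform, $x'\in C$ is uniform among the vertices far from $x$, and $u,u'\in C'$ are uniform among the neighbors of $x$ and $x'$, respectively. As $\mathcal P$ is equitable, each entry is uniformly distributed on its cell. Let $(y,y',v,v')$ be an independent copy.

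Consider the $16$ pairs with one entry from each tuple. With probability greater than $1-16\delta$, those within a cell are all near and those between the two cells are all far. Put $\eta=1/100$. The set $C\cup C'$ can be covered by $N$ sets of diameter at most $\eta$, for an absolute constant $N$. So, with probability at least $N^{-4}$, corresponding entries of the two tuples have distance at most $\eta$. For $\delta\le N^{-4}/16$, both events can occur together. We fix such tuples.

The lengths $|xx'|$ and $|xu|$ differ from $1$ by at most $\eta$, since $|yx'|\le1<|xx'|$ and $|xu|\le1<|yu|$. Let $t$ be the unit vector in the direction of $y-x$.

- From $|yx'|<|xx'|$ and $|xy'|<|yy'|$ we get $\langle t,x'-x\rangle>0>\langle t,y'-y\rangle$. Hence $|\langle t,x'-x\rangle|\le2\eta$.
- From $|xu|<|yu|$ and $|yv|<|xv|$ we get $\langle t,u-x\rangle<\eta$ and $\langle t,v-y\rangle>-\eta$. Hence $|\langle t,u-x\rangle|\le3\eta$.

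Therefore, $u-x$ is within $10\eta$ of $x'-x$ or of $x-x'$. In the first case $u$ would be near $y'$. So $u$ is within $10\eta$ of $2x-x'$. By symmetry, $u'$ is within $10\eta$ of $2x'-x$. This gives $|uv'|\ge3-21\eta$, although $u$ and $v'$ are near. ∎

### 3.3. The Cyclic Order of a Link

We now order the blocks of a wide link $(C,C')$.

*Near links.* Both cells are cliques by Lemma 3.3. The far pairs between them have density greater than $1/2$, so they form a connected graph, and Lemma 3.2 applies. Two sparse edges $xu$ and $yv$ from different blocks form a square, so $x<y$ exactly if $u<v$. This comparison does not change if we replace one of the edges by an edge that shares an end with it. Hence, it depends only on the two blocks. We obtain a linear order on the blocks, which we close up to a cyclic order.

*Far links.* Let $xu$ be a sparse edge with $x\in C$, and let $y\in C$ lie in another block. Then $|yu|\le1<|xu|$, and so $\langle x-u,x-y\rangle>0$. Now choose one sparse edge $x_iu_i$ from each block. The linear function $\langle x_i-u_i,\cdot\rangle$ attains its maximum over the chosen points of $C$ only at $x_i$. So these points are in strictly convex position, and their cyclic order is that of the directions $x_i-u_i$. In the same way, the points $u_i$ appear in the cyclic order of the directions $u_i-x_i$, which is the same order.

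Replacing one edge by an edge that shares an end with it leaves the chosen points of one side unchanged. Thus, the cyclic order does not depend on the choice. We have shown the following.

**Observation 3.4.** *The blocks of a wide far link have a cyclic order such that any three vertices of one side that lie in distinct blocks form a non-degenerate triangle, whose counterclockwise order is the order of their blocks.*

### 3.4. Compatibility of Links

A *cyclic partition* of a cell is a partition together with a cyclic order of its classes, considered up to reversal. Two cyclic partitions are *compatible* if they can be oriented so that they agree on every triple of vertices that lies in three distinct classes of both. Every wide link at $C$ gives a cyclic partition of $C$. The following lemma is the geometric core of this paper.

**Lemma 3.5.** *The cyclic partitions of any two wide links at the same cell are compatible.*

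We first bound the angles of a square. Fix a vertex $x$. For a point $p$ with $0<|xp|\le1$, let
$$\beta(p)=\arccos(|xp|/2)\in[60^\circ,90^\circ).$$
The unit disk around $p$ meets the unit circle around $x$ in the arc of all directions within $\beta(p)$ of the direction of $p$.

**Lemma 3.6.** *Let $(x,y,v,u)$ be a square with angle $\theta$ at $x$. Then*
$$0<\beta(u)+\beta(y)-\theta<60^\circ\qquad\text{and}\qquad\beta(u)+\beta(y)<150^\circ.$$

*Proof.* Put $a=\beta(u)$ and $b=\beta(y)$. The segment $xv$ crosses the unit circle around $x$. By strict convexity, the crossing point is interior to the unit disks around $u$ and $y$. Hence $\theta<a+b$.

For fixed $a$ and $b$, the distance $|uy|$ increases with $\theta$. At $\theta=a+b$, its square would be
$$4\cos^2a+4\cos^2b-8\cos a\cos b\cos(a+b)=4\sin^2(a+b).$$
Since $|uy|>1$ and $a+b\ge120^\circ$, we obtain $a+b<150^\circ$.

It remains to show that $|uy|$ would be at most $1$ at $\theta=a+b-60^\circ$. Let $q$ and $q'$ be the points of the unit circle around $x$ in directions $0^\circ$ and $60^\circ$. Place $u$ in direction $a$ and $y$ in direction $60^\circ-b$. Then $u$ lies on the arc from $q'$ to $x$ of the unit circle around $q$, and $y$ lies on the arc from $q$ to $x$ of the unit circle around $q'$. Both points belong to the Reuleaux triangle with corners $x,q,q'$, which has diameter $1$. ∎

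*Proof of Lemma 3.5.* Two far links are compatible by Observation 3.4.

Next, consider a near link and a far link at $C$. Let $x,y,z\in C$ lie in distinct blocks of both, with $x<y<z$ in the order of the near link. By Observation 3.4, it suffices to show that the triangle $xyz$ is always oriented clockwise. Let $u$ and $w$ be sparse neighbors of $y$ in the near link and the far link, respectively. By Lemma 3.2, $u$ lies to the left of both directed lines $xy$ and $yz$.

Assume that the triangle is counterclockwise. Then $u$ lies inside its angle at $y$. It does not lie in the triangle itself, which has diameter at most $1$, because $u$ is far from $x$. So the segment $yu$ meets the segment $xz$. However, $y$ and $u$ are strictly closer to $u$ than to $w$, whereas $x$ and $z$ are strictly closer to $w$ than to $u$. Hence, the bisector of $u$ and $w$ separates the two segments, a contradiction.

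Finally, consider two near links at $C$. Call $x,y\in C$ *separated* if they lie in distinct blocks of both links. Since the links are wide, any two vertices are separated from a common third vertex. So it suffices to prove the following for each $x$: the two linear orders either agree on all separated pairs containing $x$, or disagree on all of them. Then they agree everywhere or disagree everywhere on separated pairs.

Let $u$ and $u'$ be sparse neighbors of $x$ in the two links. Assume that the orders agree on $x,z$ and disagree on $x,y$. Write $\alpha(p)$ for the direction of $p$ as seen from $x$. By Lemma 3.2, after possibly reflecting the plane and exchanging $u$ with $u'$, the following holds. The point $z$ lies counterclockwise from both $u$ and $u'$, while $y$ lies counterclockwise from $u$ and clockwise from $u'$. By Lemma 3.6, there are $\omega_1,\dots,\omega_4\in(0^\circ,60^\circ)$ such that, modulo $360^\circ$,
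$$\begin{aligned}
\alpha(z)-\alpha(u)&=\beta(u)+\beta(z)-\omega_1, & \alpha(z)-\alpha(u')&=\beta(u')+\beta(z)-\omega_2,\\
\alpha(y)-\alpha(u)&=\beta(u)+\beta(y)-\omega_3, & \alpha(u')-\alpha(y)&=\beta(u')+\beta(y)-\omega_4.
\end{aligned}$$
Each row determines $\alpha(u')-\alpha(u)$. Comparing the two values gives
$$2\bigl(\beta(u')+\beta(y)\bigr)\equiv\omega_2+\omega_3+\omega_4-\omega_1\pmod{360^\circ}.$$
By Lemma 3.6, the left side lies in $[240^\circ,300^\circ)$. The right side lies in $(-60^\circ,180^\circ)$. This is impossible. ∎

The *overlap graph* of two partitions of a cell is the bipartite graph on their classes in which two classes are adjacent if they intersect.

**Lemma 3.7.** *Let two compatible cyclic partitions have at least $12$ classes each and a biregular overlap graph. Then one of them refines the other, or the overlap graph is a cycle.*

*Proof.* Let $a$ and $b$ be the two degrees, and let $e$ be the number of edges. If $a=1$ or $b=1$, then one partition refines the other. So let $a,b\ge2$.

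Take any edge $BB'$ of the overlap graph, and cut the two cyclic orders at $B$ and $B'$. This orders the remaining classes linearly on two parallel lines. Compatibility, applied to triples that contain a fixed vertex of $B\cap B'$, shows that no two of the remaining edges cross. Hence, deleting $B$ and $B'$ leaves a forest. Therefore
$$e\le(e/a+e/b-3)+(a+b-1).$$
If $(a,b)\ne(2,2)$, then $1-1/a-1/b\ge1/6$. With $e\ge12\max(a,b)$, we get $2\max(a,b)\le a+b-4$, which is false. So the overlap graph is a disjoint union of cycles. Since deleting the ends of one edge leaves a forest, there is only one cycle. ∎

## 4. Splitting a Partition

A *split* of a cell is a partition of it into at least two classes, together with a frame on the set of these classes. A partition of a realized unit disk graph is *anchored* if every vertex is joined by a path to some cell of Euclidean diameter at most $2$.

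**Proposition 4.1.** *For a suitable constant $d$, there is an invariant polynomial-time procedure that, given any graph $G$ and partition $\mathcal P$, outputs a family of splits. The splits are indexed by a rule, taken from a fixed finite list, and a tuple of at most five cells.*

*Suppose that $G$ is a unit disk graph with at least two vertices, $\mathcal P$ is anchored, and the family is empty. Then $\mathcal P$ is tame and the flip graph is disconnected.*

In the remainder of this section we describe the procedure. It has three stages. Each rule of a stage is applied to all tuples of cells, and we stop after the first stage that finds a split. No order on the cells is used.

### 4.1. Four Kinds of Splits

A non-constant function from a cell to the integers gives a split *by value*, whose frame is the single labeling that sorts the values. A partition into at least $2$ and at most $11$ classes gives a *small* split, whose frame consists of all labelings. The next two lemmas provide the other kinds. Put $\varepsilon=\delta^{64}/64$.

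**Lemma 4.2.** *Let $R\subseteq C\times C'$ be biregular, with $0/1$-matrix $M$ and density $\rho$. Let $M_0$ arise from $M$ by subtracting $\rho$ from every entry. If the operator norm of $M_0$ is at least $\varepsilon\sqrt{|C||C'|}$, then a split of $C$ can be computed from $R$, invariantly and in polynomial time.*

*Proof.* The positive semidefinite matrix $M_0M_0^{\mathsf T}$ has trace at most $|C||C'|$ and annihilates the constant vectors. So the eigenspace of its largest eigenvalue has dimension $D\le\varepsilon^{-2}$ and contains a non-constant vector. Project the standard basis vectors $e_x$, for $x\in C$, orthogonally onto this eigenspace. Put two vertices into the same class if their projections coincide. There are at least two classes, and we identify them with their projections.

Every ordered basis consisting of classes gives a labeling: sort the classes lexicographically by their inner products with the basis. Keep the labelings for which the Gram matrix of all classes is lexicographically least. They form a coset of the isometry group of the set of classes, which is a finite subgroup of $O(D)$.

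By Jordan's theorem [Jor78], such a group has an abelian normal subgroup whose index is bounded by a function of $D$. So it lies in $\Gamma_d$ if $d$ is large enough in terms of $\varepsilon$. There are at most $|C|^D$ bases. Exact arithmetic and sign tests in the number field generated by the eigenvalue take polynomial time. ∎

We fix $d\ge11$ as required by this proof. To *test* a relation $R\subseteq C\times C'$ means the following. If the degrees on a side are not constant, split that side by value. Otherwise, apply Lemma 4.2 if its hypothesis holds.

**Lemma 4.3.** *Given a transitive cyclic or dihedral permutation group $H$ on a set $Q$, a frame on $Q$ can be computed invariantly and in polynomial time.*

*Proof.* A point of $Q$ and an ordered pair of generators of $H$ determine a labeling by breadth-first search. Keep the labelings that make the labeled pair of generators lexicographically least. They form a coset of the normalizer of $H$ in the symmetric group on $Q$. This normalizer is solvable. Indeed, the centralizer of the transitive group $H$ is isomorphic to a quotient of a subgroup of $H$, and $\operatorname{Aut}(H)$ is solvable. ∎

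### 4.2. Making the Partition Tame

**Stage 1.** Test the nearness relation of every pair of cells.

**Lemma 4.4.** *If $G$ is a unit disk graph, $\mathcal P$ is anchored and Stage 1 finds no split, then $\mathcal P$ is tame.*

*Proof.* The partition is equitable. Assume that a pair $(C,C')$ has density $\rho\in[\delta,1-\delta]$. Choose $x_1,\dots,x_4\in C$, and $u_S\in C'$ for each $S\subseteq[4]$, independently and uniformly. Consider the event that $u_S$ is near $x_i$ exactly if $i\in S$. Its probability is the expectation of a product of $64$ factors of the form $M(x_i,u_S)$ or $1-M(x_i,u_S)$.

Replace these factors, one at a time, by $\rho$ or $1-\rho$. As Lemma 4.2 does not apply, each replacement changes the expectation by less than $\varepsilon$. So the probability exceeds $\delta^{64}-64\varepsilon=0$. Then disks cut out all subsets of four points in the plane, which is well known to be impossible. Hence, all densities are less than $\delta$ or greater than $1-\delta$.

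Now let a cell $C$ be equal or adjacent to a cell of diameter at most $2$. Since $\mathcal P$ is equitable, $C$ has diameter at most $4$. So $C$ is covered by $64$ axis-parallel boxes of side $1/2$, and it contains a clique of size at least $|C|/64$. By regularity, $(C,C)$ has density at least $1/64$, and therefore greater than $1-\delta$. In particular, $C$ has diameter at most $2$. As $\mathcal P$ is anchored, this argument reaches every cell. ∎

The other two stages are run only if $\mathcal P$ is tame.

### 4.3. Making the Links Wide

**Stage 2.** Do the following for every link $(C,C')$.

1. Try to split $C$ by the number of vertices of $C$ in the block of a vertex. If there are between $2$ and $11$ blocks, take the small split of $C$ that they define.
2. If there is one block and both cells are cliques, let $E(x)$ be the set of sparse neighbors of $x\in C$. Call $x$ *central* if there are $y,z\in C$ such that $E(y)$ and $E(z)$ are disjoint and both meet $E(x)$. Try to split $C$ by centrality.
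3. If there is one block, the link is far and $C$ is not a clique, let $F$ be the graph of all far pairs in $C\cup C'$. It is connected. If $F$ is bipartite, take the small split of $C$ given by its bipartition. Otherwise, let $L$ be the length of a shortest odd cycle of $F$. Test the relation on $C$ of having distance at most $L/10$ in $F$.

**Lemma 4.5.** *If $G$ is a unit disk graph, $\mathcal P$ is tame and Stage 2 finds no split, then all links are wide.*

*Proof.* By rule 1, we only have to exclude a link $(C,C')$ with a single block.

Suppose first that both cells are cliques. Then $C\ne C'$, and the far pairs between the cells form a connected graph. Take the orders of Lemma 3.2, and reverse the order of $C'$ if the link is far. Then, for $y<z$ in $C$, all of $E(y)\setminus E(z)$ precedes all of $E(z)\setminus E(y)$.

Let $x_1$ be the first vertex of $C$. We claim that $E(x_1)$ is an initial segment of $C'$. Otherwise, there are $u<v$ with $u\notin E(x_1)$ and $v\in E(x_1)$. As $u$ and $v$ have the same degree, some $y$ has $u\in E(y)$ and $v\notin E(y)$. This contradicts $x_1<y$. Similarly, the sparse neighbors of the last vertex of $C$ form a final segment. The two segments are disjoint, since $\delta<1/2$.

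Thus, the graph on $C$ that joins vertices with a common sparse neighbor is connected but not complete. It has an induced path on three vertices, so some vertex is central. But $x_1$ is not central. If $y<z$ were witnesses, then all of $E(y)$ would precede an element of $E(z)\cap E(x_1)$. Then $E(y)$ would be a proper subset of $E(x_1)$, contrary to biregularity. So rule 2 finds a split.

Now suppose that one cell, say $C$, is not a clique. By Lemma 3.3, the link is far. If $F$ is bipartite, then both sides of its bipartition meet $C$, and rule 3 finds a split. So let $Z$ be a shortest odd cycle of $F$, of length $L$.

Every edge $ab$ of $F$ has an end that is adjacent in $F$ to a vertex of $Z$. Otherwise, by Lemma 3.1, consecutive vertices of $Z$ would always lie on opposite sides of the line $ab$, and $Z$ would be even. Each vertex of $Z$ is far from less than a $\delta$-fraction of each of the two cells. Counting the edges of the biregular link, we obtain $2L\delta\ge1$, so $L\ge80$. Also, every vertex of $F$ has distance at most $2$ from $Z$.

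Cut $Z$ into $20$ paths of length at most $L/20$. For one of them, the set $X$ of vertices of $C$ within distance $2$ of it has size at least $|C|/20$. Any two vertices of $X$ have distance at most $L/20+4\le L/10$. A shortest odd cycle is isometric. Hence, a vertex of $C$ that is equal or adjacent to the opposite vertex of $Z$ has distance greater than $L/10$ from all of $X$.

If the tested relation is not regular, we obtain a split by value. Otherwise, its density $\rho$ is at most $19/20$. The Rayleigh quotient of $M_0$ at the indicator vector of $X$ is then $(1-\rho)|X|\ge|C|/400$. So Lemma 4.2 yields a split. ∎

### 4.4. Transporting Partitions Along Links

To *compare* two partitions of a cell with at least $12$ classes each, we form their overlap graph. If it is not biregular, we split the cell by value, using the degree of the class of a vertex on a side where the degrees vary. If it is a cycle, its dihedral group acts transitively on the classes of each partition, and Lemma 4.3 gives a split for each of the two.

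**Stage 3.** If there are links and all are wide, let $q$ be the least number of blocks of a link. For each link $(C_0,C_0')$ with $q$ blocks, perform the following *run*. Assign to $C_0$ its partition $\pi_{C_0}$ into these blocks. Then repeat the following two steps.

1. For every cell $C$ with an assigned partition and every link $(C,C')$, compare $\pi_C$ with the partition of $C$ into blocks. If the blocks refine $\pi_C$, then $\pi_C$ groups the blocks into $q$ sets. These define a partition of $C'$, which the link *proposes*.
2. For every cell, compare any two of its proposed or assigned partitions. If they are all equal, assign this partition to the cell.

The run ends with the first step that finds splits, and it outputs them. It is abandoned if a step finds no split although a required refinement or equality fails.

Otherwise, the run reaches a stable state. Then every link $(C,C')$ at a reached cell defines a bijection between $\pi_C$ and $\pi_{C'}$. The closed walks of links at $C_0$ give a permutation group $H$ on $\pi_{C_0}$. It is generated by the fundamental cycles and can be computed in polynomial time. If $H$ is transitive and is cyclic or dihedral, the run outputs the split $\pi_{C_0}$ with the frame of Lemma 4.3.

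Each split is identified by the initial link, the cell that is split, and at most two further cells from which the compared partitions come.

*Proof of Proposition 4.1.* The procedure is invariant and takes polynomial time. Suppose that it finds no split for an anchored partition of a unit disk graph. By Lemmas 4.4 and 4.5, the partition is tame and all links are wide. If there is no link, then the flip graph has no edges, and we are done.

Otherwise, consider a run of Stage 3. Say that a cyclic partition *comes from* a link at $C$ if its classes are unions of blocks and its cyclic order agrees with that of the link on all triples from distinct classes. By Lemma 3.5, any two cyclic partitions that come from links at $C$ are compatible.

We show by induction that every proposed or assigned partition has a cyclic order with which it comes from a link. This holds for $\pi_{C_0}$. In step 1, the partition $\pi_C$ is compatible with the link $(C,C')$. As no split is found, Lemma 3.7 shows that one of the two partitions refines the other. By the minimality of $q$, the blocks refine $\pi_C$. By compatibility, $\pi_C$ comes from this link. The link has a single cyclic order for both of its sides, so the proposed partition comes from $(C',C)$.

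In step 2, all partitions have $q$ classes and are compatible. By Lemma 3.7 they are equal, and their cyclic orders agree up to reversal.

Hence, the run reaches a stable state, and all its bijections preserve the cyclic orders up to reversal. So $H$ is a subgroup of a dihedral group, and it is cyclic or dihedral. As no split is found, $H$ is not transitive. A path of the flip graph between two vertices of $C_0$ follows a closed walk of links, so the classes of its ends lie in the same orbit of $H$. Therefore, the flip graph is disconnected. ∎

## 5. Canonization

We can now prove the main result of this paper.

**Theorem 5.1.** *There is a polynomial-time canonization algorithm for the class of unit disk graphs. The same holds for vertex-colored unit disk graphs.*

The proof uses the following lemma, which we prove afterwards.

**Lemma 5.2.** *Let $\Lambda$ be a frame, and let $J$ be a set of pairs, each consisting of a string and a subframe of $\Lambda$. Then a frame on $J$ can be computed invariantly and in polynomial time.*

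*Proof of Theorem 5.1.* An *instance* consists of a graph $G$, a partition $\mathcal P$ and a frame $\Lambda$ on $\mathcal P$. Each $\lambda\in\Lambda$ colors the vertices by the labels of their cells. A *solution* consists of a subframe $\Lambda^*\subseteq\Lambda$ and a colored graph $f$ on $[|V(G)|]$ such that every $\lambda\in\Lambda^*$ turns $G$ into a colored graph isomorphic to $f$. We describe an invariant recursive algorithm that computes a solution or rejects.

We repeatedly use the following step, which we call *lifting*. Suppose that a graph is colored by the elements of a set $\Omega$, and that all labelings of a frame $\Lambda'$ on $\Omega$ turn it into a graph isomorphic to $f'$. Let $g\colon\Omega\to\mathcal P$ be a map. Assemble $\Lambda$ and $\Lambda'$, in this order, and restrict the result by the graph of $g$. This induces a subframe $\Lambda^*$ of $\Lambda$. It also fixes a map $\hat g$ between labels such that every $\lambda\in\Lambda^*$ satisfies $\lambda\circ g=\hat g\circ\lambda'$ for some $\lambda'\in\Lambda'$. Recoloring $f'$ by $\hat g$ gives a solution for the same graph, now colored by $\mathcal P$ via $g$.

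An instance with one vertex is trivial. For any other instance, we run the procedure of Proposition 4.1 and distinguish three cases.

*Case 1: There are splits.* The frame $\Lambda$ induces a frame on their index set. By assembly, we obtain a frame $\Lambda_1$ on the disjoint union $K$ of $\mathcal P$ and the sets of classes of all splits. Let $\mathcal P'$ be the common refinement of $\mathcal P$ and all splits.

Each $P\in\mathcal P'$ is determined by the set of members of $K$ that contain it. Restricting $\Lambda_1$ by this set gives a string and a subframe, and this pair again determines $P$. So Lemma 5.2 yields a frame on $\mathcal P'$. We solve the resulting instance recursively and lift its solution along the inclusion map $\mathcal P'\to\mathcal P$.

*Case 2: There is no split, and the flip graph is disconnected.* First, restrict $\Lambda$ by the relation that records which pairs of cells are complemented, and call the result $\Lambda$ again. From now on, the labels tell us how to pass between $G$ and its flip graph.

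Let $V_1,\dots,V_s$ be the components of the flip graph. For each $j$, solve the instance consisting of $G[V_j]$, the traces of the cells on $V_j$, and the induced frame. Lift the solution to $\mathcal P$ and complement the appropriate edges. We obtain a colored graph $f_j$ and a subframe $\Lambda_j\subseteq\Lambda$ whose labelings all turn the $j$-th component of the flip graph into a graph isomorphic to $f_j$.

Let $J$ be the set of distinct pairs $(f_j,\Lambda_j)$. Compute a frame on $J$ by Lemma 5.2. Restrict it by the map that sends a pair to its graph and to the number of components that produce it. Assemble a frame on $J\times\mathcal P$, where the copy of $\mathcal P$ that belongs to $(f_j,\Lambda_j)$ carries the frame $\Lambda_j$.

Color each vertex by the pair of its component and by its cell. All labelings of the assembled frame turn the flip graph into the same colored graph, up to isomorphism. It is the disjoint union of the graphs $f_j$, with their multiplicities and with shifted colors. We lift along the projection $J\times\mathcal P\to\mathcal P$ and undo the complementation. This gives a solution.

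*Case 3: There is no split, and the flip graph is connected.* We reject the input.

All steps are invariant. Along a branch of the recursion, the number $2|V(G)|-|\mathcal P|$ strictly decreases. The calls at any one depth work on disjoint vertex sets. So there are $O(n^2)$ calls for an input with $n$ vertices, and each takes polynomial time apart from its recursive calls.

Now let $G$ be a unit disk graph with an anchored partition. By Proposition 4.1, Case 3 does not occur. In Case 1, the refined partition is again anchored. In Case 2, the partition is tame. So all cells have diameter at most $2$, and the new instances are anchored as well. Hence, the algorithm never rejects.

Finally, let $G$ be a connected colored unit disk graph. For each vertex $v$, take the partition into color classes with $v$ singled out. This partition is anchored. As its frame, take the single labeling that puts $\{v\}$ first and sorts the other cells by color. Solve the instance and restore the original colors in $f$. The least of the resulting graphs, over all $v$, is the canon of $G$. For a disconnected graph, we sort the canons of its components. ∎

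It remains to prove Lemma 5.2.

*Proof of Lemma 5.2.* We sort the pairs by their strings and by the groups of their subframes, treat each sort separately, and concatenate the results. So we may assume that $J$ is a set of $m$ distinct subframes of $\Lambda$ with a common group $\Delta$. Let $\Gamma$ be the group of $\Lambda$, and let $n$ be its degree.

The *trace* of a set of labelings on a set $B$ of labels is the set of their inverses, restricted to $B$. The recursion carries a $\Gamma$-invariant set $A$ of labels, with complement $B$, such that every member of $J$ has the same trace on $B$ as $\Lambda$. In particular, $\Delta|_B=\Gamma|_B$. Initially, $A$ contains all labels. If $m=1$, there is nothing to do. If $m\ge2$, then $|A|\ge2$. All choices below concern only labels and groups, so the construction is invariant.

*Suppose that $\Gamma$ is not transitive on $A$.* Let $A_1$ be the orbit of the least label in $A$, and let $A_2=A\setminus A_1$. Let $J'$ be the set of traces of the members of $J$ on $B\cup A_1$. After renumbering, these are subframes of the trace of $\Lambda$. We obtain a frame on $J'$ recursively, with $A_1$ in place of $A$.

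For $P\in J'$, let $J_P$ consist of the members of $J$ with trace $P$. They are subframes of the frame of all $\lambda\in\Lambda$ whose trace belongs to $P$. We obtain a frame on $J_P$ recursively, with $A_2$ in place of $A$. Assembly gives a frame on $J$.

*Suppose that $\Gamma$ is transitive on $A$.* Choose a system of $q\ge2$ blocks of imprimitivity, possibly singletons, on which $\Gamma$ acts primitively. Let $\Gamma_1$ be the kernel of this action. Its index is at most $q^c$. Put
$$\Delta_1=\Delta\cap\Gamma_1,\qquad\Gamma_2=\{\gamma\in\Gamma_1\mid\gamma|_B\in\Delta_1|_B\}.$$
Since $\Gamma|_B=\Delta|_B$, the index of $\Gamma_2$ in $\Gamma$ is at most $q^{2c}$. Also, $\Delta\cap\Gamma_2=\Delta_1$.

Divide $\Lambda$ into cosets $M$ of $\Gamma_2$. Each $\lambda\in\Lambda$ labels these cosets by the rank of $M\lambda^{-1}$ among the right cosets of $\Gamma_2$ in $\Gamma$. These labelings form a frame, whose group is a quotient of $\Gamma$.

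For each $M$, let $J_M$ be the set of non-empty intersections of $M$ with members of $J$. They are distinct cosets of $\Delta_1$ and have the same trace on $B$ as $M$. So we recursively obtain a frame on each non-empty $J_M$, and by assembly a frame on their disjoint union. The members of $J$ correspond to disjoint non-empty subsets of this union. Hence, we get an induced frame on $J$.

To bound the running time, give a call the weight $(m-1)t^c$, where $t$ is the size of the largest orbit on $A$. In the intransitive case, we have
$$(|J'|-1)+\sum_{P\in J'}(|J_P|-1)=m-1,$$
and $t$ does not grow. In the transitive case, each member of $J$ meets exactly $r=[\Delta:\Delta_1]\le q^c$ cosets $M$. So the numbers $|J_M|-1$, for non-empty $J_M$, sum to at most $r(m-1)$, while $t$ drops by a factor of at least $q$.

In both cases, the total weight does not increase. Hence, there are at most $mn^c$ non-trivial calls at each depth. The set $A$ shrinks at least in every second step, so the depth is at most $2n$. The running time is therefore polynomial. ∎

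## 6. Implications

Comparing canons decides isomorphism. Since Theorem 5.1 allows colors, an isomorphism can then be found by fixing one vertex at a time.

**Corollary 6.1.** *The isomorphism problem for unit disk graphs can be solved in polynomial time.*

The hardness of recognizing unit disk graphs is no obstacle to a logical characterization.

**Corollary 6.2.** *There is a logic that captures PTIME on the class of unit disk graphs.*

*Proof.* The algorithm of Theorem 5.1 is invariant and runs in polynomial time on every graph. Whenever it does not reject, its output is isomorphic to its input. So the graphs that it does not reject form an isomorphism-closed class $\mathcal D$, which is decidable in polynomial time and contains all unit disk graphs.

As sentences, take the FP-sentences over ordered graphs. Say that $G$ satisfies a sentence if $G\in\mathcal D$ and the canon of $G$, with its natural order, satisfies it. This relation is isomorphism-invariant and can be evaluated in polynomial time. By the Immerman–Vardi theorem [Imm86, Var82], every isomorphism-invariant polynomial-time property agrees on $\mathcal D$ with a sentence. ∎

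In dimension three, the picture changes completely. *Unit ball graphs* are defined like unit disk graphs, with points in $\mathbb R^3$.

**Proposition 6.3.** *Graph isomorphism reduces in polynomial time to isomorphism of unit ball graphs.*

*Proof.* Passing to incidence graphs, we may start from a bipartite graph $B$ with distinguished sides $I$ and $J$. We may assume that it has no isolated vertices and that $|I|,|J|\ge2$.

Define $G_B$ as follows. Make each of the three sets $I$, $J$ and $E(B)$ a clique, and join every edge of $B$ to its two ends. Add a vertex $s$ adjacent to all of $J$, and a vertex $t$ adjacent only to $s$. Then $t$ is the only vertex of degree $1$. The sets $J$, $E(B)$ and $I$ consist of the vertices at distance $2$, $3$ and $4$ from $t$. So $G_B$ and $B$ determine each other up to isomorphism.

To realize $G_B$, number both sides by positive integers. For small $\eta>0$, place

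- the edge $ij$ at $\bigl(\eta i,\ \eta j,\ \eta^2(i^2-j^2)/2\bigr)$,
- the vertex $j\in J$ at $\bigl(0,\ 2\eta j,\ 1-\eta^2(j^2+\tfrac12)\bigr)$,
- the vertex $i\in I$ at $\bigl(2\eta i,\ 0,\ -1+\eta^2(i^2+\tfrac12)\bigr)$, and
- $s$ and $t$ at $(0,0,3/2)$ and $(0,0,9/4)$.

The squared distance between the edge $ij$ and the vertex $j'\in J$ is
$$1+\eta^2\bigl(2(j-j')^2-1\bigr)+O(\eta^4).$$
For sufficiently small $\eta$, it is at most $1$ exactly if $j=j'$. The computation for $I$ is symmetric, and all other adjacencies are immediate. ∎

## 7. Conclusion

We have shown that unit disk graphs admit polynomial-time canonization. This determines the complexity of their isomorphism problem up to polynomial time, and it adds a geometric class of unbounded clique width to the classes on which PTIME is captured. The degree of our polynomial is large, and we have not tried to reduce it.

Our algorithm uses permutation groups, and we do not know whether they are needed. It remains open whether FP+C captures PTIME on unit disk graphs. Lemma 3.5 shows that matchings between cliques are very rigid, which may help in answering this question.

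It would also be interesting to treat disks of different radii, or translates of other convex sets. The contradiction at the end of the proof of Lemma 3.5 leaves no room in the angles $60^\circ$ and $150^\circ$. For other shapes, both a polynomial-time algorithm and a hardness result therefore seem possible.
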